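\documentclass[a4paper]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
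\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\diag}{diag}

\newtheorem{Lem}{Lemma}
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}

\title[Reciprocity for rigid meromorphic cocycles]{On the reciprocity law for rigid meromorphic cocycles in mixed signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The special values of quaternionic and Bianchi rigid meromorphic cocycles are conjectured to lie in class fields of number fields with both real and complex places.
We prove the expected reciprocity and factorization laws up to a Hecke operator and a $p$-adic limit of global units, for odd primes $p$ that are inert in the ground field and unramified in the field of the special point.
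The proof deforms Hilbert theta series of weight one modulo $p^k$.
Auxiliary primes are used to overcome the obstruction coming from units and are removed afterwards.
\end{abstract}

\maketitle

\tableofcontents

\subsection*{Introduction}
Darmon and Vonk conjecture in \cite{DV} that the values of rigid meromorphic cocycles for $\SL_2(\Z[1/p])$ at real quadratic points behave like differences of singular moduli:
they should be algebraic, satisfy a Shimura reciprocity law and have a factorization of Gross--Zagier type.
Gehrmann \cite{Ge} defines such values for quaternion algebras over totally real fields.
Two extensions of the conjecture have been tested numerically.
Guitart, Masdeu and Xarles \cite{GMX} consider quaternion algebras that are split at one real place.
Darmon, Gehrmann and Lipnowski \cite{DGL} consider orthogonal groups, and their main example is that of Bianchi groups, i.e.~of signature $(3,1)$ (see \cite{GGM} for computations).
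In both settings the values should lie in abelian extensions of fields of mixed signature.
These are in general out of reach of complex multiplication, and the evidence known to us is experimental.

We prove the reciprocity and factorization laws in both settings up to an ambiguity coming from units.
Let $V$ be a four-dimensional quadratic space over a totally real field $F$.
A big special point comes with a quartic extension $E/F$ and an abelian extension $H/E$.
The values at this point and at its conjugates form an element $\bJ\in(H\otimes\Q_p)^\times$.
After applying a Hecke operator, which does not depend on the point, we show that
$$\bJ^N=\beta\cdot\mathbf{u}\qquad\mbox{with}\quad N\geq 1,\quad \beta\in H^\times,\quad \mathbf{u}\in\overline{\cO_H^\times},$$
and we give the valuation of $\beta$ at every prime not dividing $p$ (Theorem \ref{main}).
The bar denotes $p$-adic closure.
For all other signatures, and so for all indefinite quaternion algebras, we prove the same statement for the local norms of the values.

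Suppose for example that $V$ has signature $(3,1)$ over $\Q$.
Each character of $\Gal(H/E)$ that occurs contributes four $p$-adic logarithms to $\bJ$.
The theorem determines this vector up to a multiple of the vector of logarithms of a single unit.
The ambiguity disappears in the minus part of every CM subfield of $H$, where we get algebraicity itself (Corollary \ref{exact}).
In general we do \emph{not} prove that $\mathbf{u}$ is a global unit, so algebraicity in mixed signature remains open.
We assume throughout that $p$ is odd, inert in $F$ and unramified in $E$.

The strategy descends from the analytic proof of Gross and Zagier \cite{GZ}.
Its $p$-adic form, in which one restricts a first order deformation of a weight one Hilbert modular form to the diagonal, is due to Darmon, Pozzi and Vonk \cite{DPV}.
Daas \cite{Da} applied it to CM values of $p$-adic theta functions, and Darmon and Vonk have announced work in this direction for real quadratic fields.
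That such deformations of theta series involve logarithms of algebraic numbers was discovered by Darmon, Lauder and Rotger \cite{DLR}.
Our use of incoherent spaces follows \cite{KRY} and \cite{BKY}, and ordinary projections of theta series appear in \cite{BDGR}.

Units cause two difficulties.
First, the units of $H$ make the dimension of the relevant tangent spaces depend on conjectures of Leopoldt type.
We avoid computing it by working with integral deformation rings.
Second, the units of $E$ prevent most idele class characters of $H$ from defining a nearly ordinary deformation at all.
We correct these characters modulo $p^k$ by allowing ramification at auxiliary primes of Taylor--Wiles type.
The error this creates is shown to be a Kudla--Millson theta lift (Lemma \ref{error}), and the auxiliary primes are then removed by making two disjoint choices.

\subsection*{Setup}
Let $F$ be a totally real field of degree $d$ with adele ring $\A$, and let $p$ be an odd prime that is inert in $F$.
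Let $(V,q)$ be a four-dimensional quadratic space over $F$ with $V_p\cong(\mathrm{M}_2(F_p),\det)$.
We assume that its signature at a real place $w$ is $(4-s_w,s_w)$ with $s_w\leq 2$, and that $s=\sum_w s_w$ is positive.
Put $G=\mathrm{Spin}(V)$.
The two settings mentioned above are covered by the condition
\begin{equation}\label{star}
\mbox{$s=1$, or $s=2$ and $V$ is a quaternion algebra with its reduced norm.}\tag{$\ast$}
\end{equation}

We fix a non-zero $\Z$-valued Schwartz function $\varphi$ on $V(\A^{p\infty})$.
The \emph{genus} of $(V,\varphi)$ consists of the pairs $(V',\varphi\circ g)$, where $V'\cong V$ and $g\colon V'(\A^{p\infty})\to V(\A^{p\infty})$ is an isometry.
It has finitely many isomorphism classes.
We choose a prime $\fl\nmid 2p$ of $F$, unramified over $\Q$, such that $V_\fl\cong(\mathrm{M}_2(F_\fl),\det)$ and $\varphi=\varphi^\fl\otimes 1_{\mathrm{M}_2(\cO_\fl)}$.
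Let $\ell$ be its norm and $\varpi\in F_\fl$ a uniformizer.
Let $K\subseteq\SL_2(\A^{p\infty})$ be a neat principal congruence subgroup, of level prime to $\fl$, that fixes $\varphi$ in the Weil representation.

Weil representations and Whittaker models refer to the standard additive characters $\mathbf{e}$.
Artin maps send uniformizers to arithmetic Frobenius elements.
We fix an isomorphism $\overline{\Q}_p\cong\C$.

\section{Rigid meromorphic cocycles}

\subsection{Kudla--Millson divisors}\label{Divisors}
We recall the constructions of \cite{DGL}, Sections 1--3, which work in the same way over $F$.
Everything in this section applies to each member of the genus.

Let $X_\infty$ be the symmetric space of maximal negative subspaces of $\bigoplus_{w\mid\infty}V_w$, and orient these subspaces continuously.
Let $V_+\subseteq V$ be the set of vectors with $q(v)$ totally positive.
For $v\in V_+$ the subspaces orthogonal to $v$ form a cooriented submanifold $\Delta_v\subseteq X_\infty$ of codimension $s$.
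The $p$-adic symmetric space $X_p$ consists of the isotropic lines $[\xi]$ in $V\otimes_F\C_p$ that are not orthogonal to an isotropic line of $V_p$.
It is a product $\mathcal{H}_p\times\mathcal{H}_p$ of two $p$-adic upper half planes, and $\langle v,\xi\rangle=0$ is the graph $z_1=vz_2$.
Let $\Div^\dagger$ be the group of locally finite sums of such graphs with $v\in V_+$.
Let $\mathcal{M}^\times$ be the group of meromorphic functions with divisor in $\Div^\dagger$, and $\mathcal{A}^\times$ the group of invertible analytic functions.
By \cite{GS}, Section 1.1, we have $\mathcal{M}^\times/\mathcal{A}^\times=\Div^\dagger$, and $\mathcal{A}^\times/\C_p^\times$ is the sum of the groups of $\Z$-valued harmonic cochains on the two Bruhat--Tits trees.

Let $\Gamma$ be the stabilizer of $\varphi$ in $G(F)$, a $p$-arithmetic group.
For totally positive $m\in F$ the cochain
\begin{equation}\label{cochain}
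\sigma\longmapsto\sum_{q(v)=m}\varphi(v)\,(\sigma\cdot\Delta_v)\,[v]
\end{equation}
on chains in general position defines the Kudla--Millson divisor $D(\varphi,m)\in\HH^s(\Gamma,\Div^\dagger)$.
A \emph{rigid meromorphic cocycle} is a class in $\HH^s(\Gamma,\mathcal{M}^\times)$ whose divisor is a combination of such classes.
If $f$ is a Schwartz function on $V(\A^\infty)$ fixed by an arithmetic group $\Gamma'$, the sum \eqref{cochain} for $f$ is finite and defines a class $\Theta(f,m)\in\HH^s(\Gamma',\Z[V_+])$.

The double cosets of $\diag(\varpi,\varpi^{-1})$ in the two factors of $G(F_\fl)=\SL_2(F_\fl)^2$ define self-adjoint Hecke operators $h_1,h_2$ of degree $\ell^2+\ell$.
By strong approximation they act on the homology and cohomology of every congruence subgroup that is maximal at $\fl$, provided that the action on the coefficients extends to the group obtained by dropping the condition at $\fl$.
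This holds for all modules and maps below.
We have $h_i\Theta(f,m)=\Theta(h_if,m)$, and similarly for $D$.
Counting the lattices at distance two from $\cO_\fl^2$ that contain the image of $v$ gives $h_1\varphi=h_2\varphi=h\varphi$, where
\begin{equation}\label{hecke}
(hf)(v)=1_{\cO_\fl}(q(v))f(\varpi v)+\big(\ell\cdot 1_{\varpi\cO_\fl}(q(v))-1\big)f(v)+\ell^2f(\varpi^{-1}v).
\end{equation}
Upper triangular coset representatives show that \eqref{hecke} is also the action of the double coset of $\diag(\varpi,\varpi^{-1})\in\SL_2(F_\fl)$ in the Weil representation.
We denote this operator on modular forms by $h$ as well.

The stabilizer $\Gamma_\sigma$ of a cell $\sigma$ of the product of the two trees is arithmetic, so it has finitely generated homology.
We can therefore choose $0\neq P\in\Z[X]$ such that
\begin{itemize}
\item $P(\ell^2+\ell)=0$,
\item $P(h_1)$ and $P(h_2)$ kill $\HH_i(\Gamma_\sigma,\Z)$ for $i\leq s+1$, all cells and all members of the genus, and
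\item $P(h)$ kills the Hilbert cusp forms over $F$ of weight two and level $K\times\Gamma_0(p)$.
\end{itemize}
We write $t$ both for $P(h_1)P(h_2)$ and for $P(h)^2$.
We call a group \emph{negligible} if it is killed by $t^a$ for an absolute constant $a$.
Likewise, \emph{large} means larger than an absolute constant.

\begin{Lem}\label{negligible}
The following groups are negligible:
\begin{enumerate}[(i)]
\item $\HH^i(\Gamma_\sigma,A)$ for $i\leq s+1$ and any trivial module $A$,
\item $\HH^i(\Gamma,\mathcal{A}^\times)$ for $i\leq s+1$,
\item if \eqref{star} holds, $\HH_{s-1}(\Gamma',M)$ for any arithmetic congruence subgroup $\Gamma'$ that is maximal at $\fl$ and any smooth module $M$ of its closure in $G(\A^{\fl\infty})$.
\end{enumerate}
\end{Lem}
\begin{proof}
The first claim follows from the universal coefficient theorem.
Constants and harmonic cochains have resolutions by groups of functions on the cells of the product of the trees (cf.~\cite{Ge}, Section 1.2).
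So the second claim follows from the first by Shapiro's Lemma.

The $h_i$ act on $\HH_0(\Gamma',M)$ by their degree, which proves (iii) for $s=1$.
For $s=2$ the group $G$ is a product of two $F$-groups.
As homology commutes with direct limits, we may assume that a normal congruence subgroup $N=N_1\times N_2\subseteq\Gamma'$ of level prime to $\fl$ acts trivially on $M$.
Consider the exact sequence
$$\HH_1(N_1,M)\oplus\HH_1(N_2,M)\longrightarrow\HH_1(\Gamma',M)\longrightarrow\HH_1(\Gamma'/N,M).$$
The operator $h_2$ acts by its degree on the first summand, $h_1$ does so on the second, and both do so on the last group.
Hence $t^2$ kills the middle term.
\end{proof}

\begin{Def}
Let $t^a$ kill the groups in (ii).
Then $t^aD(\varphi,m)$ lifts to a class $J'\in\HH^s(\Gamma,\mathcal{M}^\times)$.
For $n\geq 2a$ we put $J_n(\varphi,m)=t^{n-a}J'$.
\end{Def}
This rigid meromorphic cocycle does not depend on the lift.
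If $J$ is any cocycle with divisor $D(\varphi,m)$, then $J_n(\varphi,m)=t^nJ$.
In the same way, if $\Gamma_\sigma$ fixes $f$ and $n$ is large, $t^n\Theta(f,m)$ has a canonical lift
$$\Theta^0_n(f,m)\in\HH^s(\Gamma_\sigma,\Z[V_+]^0)$$
to the submodule of elements of degree zero.
We have $J_{n+1}=tJ_n$ and $\Theta^0_{n+1}=t\Theta^0_n$.

\subsection{Special values}\label{Values}
Let $L/F$ be a totally real quadratic extension in which $p=\fP_1\fP_2$ splits.
Let $E/L$ be a quadratic extension in which $\fP_1$ and $\fP_2$ are inert.
We write $e\mapsto\bar e$ for its conjugation, $\Nm$ for its norm, $\eta$ for its quadratic character and $T$ for the torus of norm one elements, viewed as a group over $F$.
The local factor of $T$ at a place $\lambda$ of $L$ is denoted by $T_\lambda$.

\begin{Def}
A \emph{special point} $x$ is given by a prime $\fP\in\{\fP_1,\fP_2\}$ and an identification $V=E$ under which $q=\Tr_{L/F}\circ Q$, where $Q=b\Nm$ and $b\in L$ is totally positive.
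The underlying point $[\xi]$ is defined by requiring that $v\mapsto\langle v,\xi\rangle$ be the embedding $E\to E_\fP\subseteq\C_p$.
\end{Def}
The kernel of this linear form on $V_p$ is an anisotropic plane, so $[\xi]\in X_p$.
It lies on none of the graphs.
In the language of \cite{DGL} these are the big special points that are unramified at $p$.
Exactly $s$ real places of $L$ split in $E$.
Since $V_p$ is split, the valuations of $b$ at $\fP_1$ and $\fP_2$ have the same parity $\epsilon_0\in\{0,1\}$.
The lattice
$$\Lambda=\{v\in V_p\mid Q(v)\in\cO_L\otimes\Z_p\}$$
is isometric to $(\mathrm{M}_2(\cO_{F_p}),p^{\epsilon_0}\det)$.
Its stabilizer $\Gamma_0\subseteq\Gamma$ is that of the unique vertex $(o_1,o_2)$ fixed by $T(F_p)$, which is the reduction of $x$.

Let $y\in E\otimes\R$ have totally positive norm.
At each split real place of $L$ the two components of $y$ have the same sign, and we let $\sgn(y)$ be the product of these $s$ signs.
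For all other $y$ we put $\sgn(y)=0$.
A \emph{sign function} on $V$ is one of the two functions $\omega=\pm\sgn$.

We fix a torsion-free subgroup $\Gamma_x$ of finite index in the norm one units of $E$ that consists of squares of norm one units fixing $\varphi$.
It has rank $s$, and it lifts to $\Gamma_0$ because squaring on $T$ factors through the spin cover.
It acts cocompactly on the flat $Z\cong\R^s$ in $X_\infty$ whose points are sums of negative lines, one at each split real place of $L$.
In coordinates with $Q=v_1v_2$ such a line is spanned by $(r,-r^{-1})$ with $r>0$, and its product with $v$ is $v_2r-v_1/r$.
It follows that, given $\omega$, we can orient $Z$ such that $Z\cdot\Delta_v=\omega(v)$ for all $v\in V_+$.
Let $[Z]\in\HH_s(\Gamma_x,\Z)$ be the fundamental class.
For every $\Gamma_x$-invariant function $f'$ on $V_+$ we get
\begin{equation}\label{unfold}
\langle\Theta(f,m),[Z]\otimes f'\rangle=\sum_{v\in\Gamma_x\backslash V,\ q(v)=m}\omega(v)f(v)f'(v).
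\end{equation}

The \emph{value} $J[x]\in\C_p^\times$ of a cocycle is obtained by restricting it to $\Gamma_x$, evaluating at $[\xi]$ and pairing with $[Z]$.
Similarly, the map $\Z[V_+]^0\to E^\times$, $\sum n_v[v]\mapsto\prod v^{n_v}$, is $\Gamma_x$-invariant.
Applying it to $\Theta_n^0(\varphi\otimes1_\Lambda,m)$ and pairing with $[Z]$ gives an element
$$\Pi_n(\varphi,m)\in E^\times.$$
Both $J_n(\varphi,m)[x]$ and $\Pi_n(\varphi,m)$ depend only on the isomorphism class of $(V,Q,\varphi,\omega)$, and both are inverted when $\omega$ changes sign.

\begin{Pro}\label{limit}
For large $n$ we have $J_n(\varphi,m)[x]=\lim_{j\to\infty}\Pi_n(\varphi,p^{2\cdot j!}m)$ in $E_\fP^\times$.
\end{Pro}
\begin{proof}
Let $j\gg0$ be such that $\varphi(p^j\,\cdot)=\varphi$.
Let $J^{(j)}\in\HH^s(\Gamma_0,\mathcal{M}^\times)$ be the image of $\Theta_n^0(\varphi\otimes1_{p^{-j}\Lambda},m)$ under $\sum n_v[v]\mapsto\prod\langle v,\xi\rangle^{n_v}$.
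Scaling by $p^j$ shows that $J^{(j)}[x]=\Pi_n(\varphi,p^{2j}m)$.

A vector with $q(v)=m$ lies in $p^{-j}\Lambda$ if and only if the distance from $o_1$ to $vo_2$ is less than $r=2j+\ord_p(m)-\epsilon_0+1$.
Let $\Omega_i\subseteq\Omega_i(r)\subseteq\mathcal{H}_p$ be the preimages of $o_i$ and of the open ball of radius $r$ around $o_i$.
Let $\Div_r$ be the free abelian group on the graphs that meet $\Omega_1(r)\times\Omega_2$.
These are also the graphs that meet $\Omega_1\times\Omega_2(r)$.
No graph meets the preimage of the product of an open edge and a vertex, so each $f\in\mathcal{M}^\times$ has a winding number there.
Let $\mathcal{E}_i$ be the set of outermost edges of the $i$-th ball, oriented outwards.
The divisor and the winding numbers over $\mathcal{E}_1\times o_2$ and $o_1\times\mathcal{E}_2$ give a map
$$\mathrm{w}\colon\mathcal{M}^\times\longrightarrow\Div_r\oplus\Z[\mathcal{E}_1]\oplus\Z[\mathcal{E}_2].$$

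The classes $J_n(\varphi,m)$ and $J^{(j)}$ have the same image in $\HH^s(\Gamma_0,\Div_r)$.
The functions defining $J^{(j)}$ have winding numbers zero.
The winding numbers of $J_n(\varphi,m)$ come from a class of $\Gamma$ with values in $\Z$-valued functions on cells, which vanishes for large $n$ by Lemma \ref{negligible} (i).
The image of $\mathrm{w}$ contains the degree zero part of each of the three summands, as one sees from the functions $\langle v,\xi\rangle/\langle v',\xi\rangle$ and $(z_i-a)/(z_i-a')$ with $a,a'\in F_p$.
So the cokernel of $\mathrm{w}$ is a trivial module.
By Lemma \ref{negligible} (i) again, for large $n$ the class $J_n(\varphi,m)/J^{(j)}$ comes from $\HH^s(\Gamma_0,\ker\mathrm{w})$.

An invertible function on $\Omega_i(r)$ with vanishing winding numbers is a constant times $1+f$ with $|f|<1$.
By the Mittag-Leffler decomposition $f$ is constant modulo $p^{r-1}$ on $\Omega_i$.
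We apply this in each variable.
It shows that the quotient of $\ker\mathrm{w}$ by the functions congruent to $1$ modulo $p^{r-1}$ on $\Omega_1\times\Omega_2$ is a trivial module.
A last application of Lemma \ref{negligible} (i) gives $J_n(\varphi,m)[x]/J^{(j)}[x]\equiv1\bmod p^{r-1}$.
\end{proof}

\subsection{Generating series}\label{Series}
For a principal congruence subgroup $K'\subseteq K$ let $\cV(K')$ be the module of $p$-adic Hilbert cusp forms for $\SL_2$ over $F$ of tame level $K'$, i.e.~of cuspidal functions on the Igusa tower over $\cO_{\C_p}$.
Let $\cV_k$ be the union of the modules $\cV(K')/p^k$.
It carries commuting actions of $\SL_2(\A^{p\infty})$ and $\cO_{F_p}^\times$.
Let $\fw\subseteq\Z_p[\cO_{F_p}^\times]$ be the ideal of weight two, generated by the elements $[z]-\mathrm{N}_{F/\Q}(z)^2$.
We use the following facts (see \cite{Hi2}, Chapter 4, and \cite{Hi1}).
\begin{enumerate}[(V1)]
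\item An element of $\cV_k$ is determined by its expansion $\sum a_m\bq^m$ at $\infty$.
Classical cusp forms of level $K'\times\Gamma_0(p)$ lie in $\cV(K')[1/p]$, compatibly with the action of $\SL_2(\A^{p\infty})$, and $\cO_{F_p}^\times$ acts on them through their weight.
\item The $K$-invariants of $\cV_k$ are $\cV(K)/p^k$.
\item The operator $a_m\mapsto\lim_j a_{p^{2\cdot j!}m}$ defines an idempotent $e_{\mathrm{ord}}$ on $\cV(K)$ commuting with $h$ and $\cO_{F_p}^\times$.
Elements of its image that are killed by $\fw$ are classical of weight two and level $K\times\Gamma_0(p)$.
\end{enumerate}
We also use the theorem of Kudla and Millson (\cite{KM}, Theorem 2), for spaces that are indefinite at one real place.
If $\Gamma'$ is a torsion-free congruence subgroup fixing $f$ and $\zeta\in\HH_s(\Gamma',\Z)$, then $\sum_m\langle\Theta(f,m),\zeta\rangle\bq^m$, completed by a constant term proportional to $f(0)$, is a Hilbert modular form of weight two.
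It depends $\SL_2(\A^\infty)$-equivariantly on $f$.
Since $P(\ell^2+\ell)=0$, it becomes a cusp form when $f$ is replaced by $tf$.

Let $\cO$ be the ring of integers of a finite extension of $\Q_p$ and put $A=\cO/p^k$.
Let $\Sigma$ be a finite set of primes not dividing $p\fl$, and $K^\Sigma$ the part of $K$ away from $\Sigma$.
Let $\varphi_i=\varphi^\Sigma\otimes\varphi_{i,\Sigma}$ be finitely many functions on $V(\A^{p\infty})$ in the genus, where the $\varphi_{i,\Sigma}$ are characteristic functions of $\cO_E$-lattices.
Put $\varphi^\flat=\sum n_i\varphi_{i,\Sigma}$ with $n_i\in\cO$.

\begin{Lem}\label{error}
Assume \eqref{star}.
Let $u\colon E^\times\to A$ be a homomorphism and $\varphi'$ an $A$-valued Schwartz function on $V_\Sigma$ such that $f'=\varphi^\flat u+\varphi'$ is a $\Gamma_x$-invariant function on $V\smallsetminus\{0\}$.
There are an absolute constant $n_0$ and an element $\mathsf{f}\in\cV_k$, fixed by $K^\Sigma$ and killed by $\fw$, such that for all $n\geq n_0$
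$$\sum_{v\in\Gamma_x\backslash V_+}\omega(v)\,(t^n\varphi^\Sigma\otimes1_\Lambda)(v)\,f'(v)\,\bq^{q(v)}=\sum_{i,m}n_i\,u(\Pi_n(\varphi_i,m))\,\bq^m+t^{n-n_0}\mathsf{f}.$$
\end{Lem}
\begin{proof}
Let $\Gamma'$ be the common stabilizer of the functions $\varphi_i\otimes1_\Lambda$.
Let $\mathcal{F}$ be the module of all functions $V_+\to A$ and $\mathcal{S}_A$ the module of $A$-valued Schwartz functions on $V_\Sigma$.
The pair $(u,\varphi')$ is $\Gamma_x$-invariant in
$$M=(\mathcal{F}\oplus\mathcal{S}_A)/A\cdot(1,-\varphi^\flat).$$
So it defines a class $\zeta=[Z]\otimes(u,\varphi')\in\HH_s(\Gamma',M)$.
We apply Lemma \ref{negligible} (iii) to the modules $A$ and $\mathcal{S}_\cO$.
For an absolute constant $a$ it shows that $t^a\zeta$ lifts to a pair $(\zeta_1,\zeta_2)$ with $\zeta_1\in\HH_s(\Gamma',\mathcal{F})$ and $\zeta_2\in\HH_s(\Gamma',\mathcal{S}_\cO)$.

The map $(f_1,f_2)\mapsto\varphi^\flat f_1+f_2$ sends $M$ to functions on $V_+$ whose support is bounded at $\Sigma$.
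These can be paired with the cochain \eqref{cochain} for $t^n\varphi^\Sigma\otimes1_\Lambda$.
By \eqref{unfold} the pairing with $\zeta$ is the left hand side.
We move $t^a$ to $\zeta$ and compute the contributions of $\zeta_1$ and $\zeta_2$.

The first is $\sum_i n_i\langle t^{n-a}\Theta(\varphi_i\otimes1_\Lambda,m),\zeta_1\rangle$.
The classes $t^{n-a}\Theta$ come from $\Theta^0_{n-a}$, so only the image of $\zeta_1$ in $\HH_s(\Gamma',\mathcal{F}/A)$ matters.
This image is $t^a([Z]\otimes u)$, and we obtain $\sum_in_iu(\Pi_n(\varphi_i,m))$.
The contribution of $\zeta_2$ is the reduction of a series with coefficients in $\cO$.
After inverting $p$, the class $\zeta_2$ is a sum of products of Schwartz functions with homology classes of torsion-free subgroups fixing them.
By the theorem of Kudla and Millson the series is a cusp form of weight two, fixed by $K^\Sigma\times\Gamma_0(p)$, and raising $n$ by one applies $t$ to it.
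The claim follows from (V1).
\end{proof}

\section{Deformations of theta series}

\subsection{Conjugates and multiplicities}\label{Conjugates}
We fix a special point $x$ with prime $\fP_1$ and the sign function $\sgn$.
Let $a$ be the idele of $L$ that equals $pb$ at $\fP_1$ and $b$ at all other places.
Then $\eta(a)=-1$, i.e.~the hermitian space $(\A_E,a\Nm)$ is incoherent.
On $\A_E$ we consider the function
$$\Phi(y)=\sgn(y_\infty)\,\varphi(y^{p\infty})\,1_{\cO_L\otimes\Z_p}(a_p\Nm y_p).$$
Let $U\subseteq T(\A)$ be the product of $T(F_p)$, the kernel of $\sgn$ in $T(F_\infty)$ and the stabilizer of $\varphi$.
By Hilbert 90 there is a finite abelian extension $H/E$ such that $e\mapsto e/\bar e$ and the Artin map identify $\Gal(H/E)$ with
$$\cC=T(\A)/T(F)U.$$
The field $H$ is Galois over $L$, and $\fP_1,\fP_2$ split completely in $H/E$.
All real places of $E$ have the same complex conjugation $c_\infty\in\cC$, the class of any $g\in T(F_\infty)$ with $\sgn(g)=-1$.

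For each finite place $\lambda$ of $L$ that is non-split in $E$ we choose a totally positive $b_\lambda\in L$ such that $b_\lambda/a$ is a local norm exactly at the places other than $\lambda$.
We take $b_{\fP_1}=b$.
Let $V^\lambda$ be the space $E$ with the forms $Q=b_\lambda\Nm$ and $q=\Tr_{L/F}\circ Q$.
An idele $y$ of $E$ is \emph{adapted to $\lambda$} if $\Nm y_\lambda=1$ and $a\Nm y=b_\lambda$ away from $\lambda$.
The adapted ideles form a torsor under $T(\A)$.

Let $y$ be adapted to $\lambda\mid p$.
The space $V^\lambda$ is split at $p$, the pair $(V^\lambda,\varphi(y\,\cdot))$ lies in the genus, and $\lambda$ defines a special point on it.
Using the sign function $\sgn(y\,\cdot)$ and the same group $\Gamma_x$ we obtain from Section \ref{Values} elements
$$J_n(y,m)\in E_\lambda^\times\qquad\mbox{and}\qquad\Pi_n(y,m)\in E^\times.$$

Now let $\lambda\nmid p$.
For a Schwartz function $f$ on $E_\lambda$ let $\bar f(\nu)$ be its mean on $\{e\mid a_\lambda\Nm e=\nu\}$, or zero if this set is empty.
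Let $\av_i(\nu)$ be the mean of $\bar f$ on $\nu+\lambda^i\mathfrak{d}^{-1}$, where $\mathfrak{d}$ is the absolute different of $L_\lambda$.
If $\nu/a_\lambda$ is not a norm, then
$$\mathrm{mult}(f,\nu)=\sum_{i\geq0}\av_i(\nu)$$
is a finite sum, and it is rational if $f$ is.
Suppose that $E_\lambda$ is absolutely unramified, $a_\lambda$ is a unit and $f=1_{\cO_{E_\lambda}}$.
For $0\leq i\leq\ord_\lambda\nu$ the means alternate between $\mathrm{N}\lambda/(\mathrm{N}\lambda+1)$ and $1/(\mathrm{N}\lambda+1)$.
So we get the familiar multiplicity $(\ord_\lambda\nu+1)/2$ for integral $\nu$, and zero otherwise.
For $y$ adapted to $\lambda$ and a pure tensor $\Phi=\Phi^\lambda\otimes\Phi_\lambda$ put
$$\Phi_y(v)=\Phi^\lambda(yv)\cdot\mathrm{mult}(\Phi_\lambda,Q(v_\lambda)),\qquad v\in V^\lambda(\A),\ v_\lambda\neq0,$$
and extend this definition linearly.
With $t$ acting through \eqref{hecke} we define
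\begin{equation}\label{mult}
d_n(y,m)=\sum_{v\in\Gamma_x\backslash V^\lambda,\ q(v)=m}(t^n\Phi_y)(v)\ \in\Q.
\end{equation}
The numbers $\nu=Q(v)$ that contribute are totally positive, have trace $m$ and lie in a fractional ideal independent of $\lambda$.
As $\nu$ determines $\lambda$, only finitely many $\lambda$ contribute for given $m$.

The valuations of such a $\nu$ at $\fP_1$ and $\fP_2$ have different parities, so their minimum is $\ord_p m$.
If $m$ is $p$-integral, the condition imposed by $\Phi$ at $p$ therefore holds automatically.
Scaling by $p^j$ then gives
\begin{equation}\label{stable}
d_n(y,p^{2j}m)=d_n(y,m)\qquad\mbox{if $j\geq0$ and }\varphi(p^j\,\cdot)=\varphi.
\end{equation}
The quantities $J_n(gy,m)$, $\Pi_n(gy,m)$ and $d_n(gy,m)$ depend only on the class of $g$ in $\cC$.
Multiplication by $c_\infty$ inverts the first two and changes the sign of the third.

Finally, we attach adapted ideles to places of $H$.
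Let $\cW$ be the Weil group of $E/L$ (see \cite{Ta}, Section 1).
It contains the idele class group $C_E$ with index two.
The local Weil group $\cW_\lambda$ is generated by $E_\lambda^\times$ and an element $j_\lambda$ with $j_\lambda e=\bar ej_\lambda$ and $j_\lambda^2=a_\lambda/b_\lambda$.
A place $\iota$ of $H$ above $\lambda$, extended to an embedding $\overline{\Q}\to\overline{E}_\lambda$ over $E$, gives a homomorphism $\theta_\iota\colon\cW_\lambda\to\cW$.
We fix a place $\iota_0$ above $\fP_1$ and put
\begin{equation}\label{yiota}
z_0=\theta_{\iota_0}(j_{\fP_1}),\qquad y_\iota=z_0^{-1}\theta_\iota(j_\lambda)\in C_E.
\end{equation}
In $C_L$ we have $z_0^2=a$ and $\Nm y_\iota=j_\lambda^2/a$.
By Hasse's norm theorem $y_\iota$ is represented by an idele adapted to $\lambda$, which we also call $y_\iota$.
Composing $\iota$ with the Artin symbol $\sigma_e$ of $e\in C_E$ replaces $\theta_\iota$ by $e^{-1}\theta_\iota e$.
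So $y_\iota$ is well defined modulo $T(F)UT_\lambda$, which does not affect the quantities above, and
\begin{equation}\label{shimura}
y_{\iota_0}=1,\qquad y_{\iota\circ\sigma_e}=(e/\bar e)\cdot y_\iota.
\end{equation}

\subsection{Nearly ordinary deformation rings}\label{Rings}
A character $\chi$ of $\cC$ is \emph{odd} if $\chi(c_\infty)=-1$.
By Tate's lifting theorem (see \cite{Se}, Section 6) it extends to a character $\psi$ of $C_E$ of finite order.
For odd $\chi$ the representation $\rho=\Ind_E^L\psi$ is totally odd, and $\psi_\infty=\sgn$ on elements of totally positive norm.
We choose a basis with $\rho(e)=\diag(\psi(e),\psi(\bar e))$ for $e\in C_E$, over a coefficient ring $\cO$ that we take large enough once and for all.

Let $S$ be a finite set of primes of $F$ with $\fl\in S$ and $p\notin S$.
We use the same letter for the places above them.
We take $S$ so large that $T(F_S)$ surjects onto $\cC$ and that, away from $S$ and $p$, the field $E$ and the characters $\psi$ are unramified, $K$ is maximal, $\varphi$ is the characteristic function of the integers of $E$, and $a$ and the $y_\iota$ with $\iota\mid p$ are units.
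A prime $\fq\nmid p$ of $L$ outside $S$ is called \emph{auxiliary} if it splits in $E$, its norm is $1$ modulo $p$, and the primes of $E$ above it have Frobenius $c_\infty$ in $H$.
Let $\Sigma$ be a finite set of auxiliary primes.
We use the same letter for the primes of $F$ below them.

For $\fP\mid p$ the character $\chi$ is trivial on $T_\fP$.
So $\psi_\fP=\mu_\fP\circ\Nm$, and $\rho$ restricts to $\mu_\fP\oplus\mu_\fP\eta_\fP$.
There are two choices of $\mu_\fP$ for each $\fP$, and we fix one for the moment.
Let $R$ be the universal ring of deformations of $\bar\rho$ that have determinant $\det\rho$, are unramified outside $S$, $\Sigma$ and $p$, and have at each $\fP$ a free quotient of rank one whose character $\delta_\fP\colon L_\fP^\times\to R^\times$ lifts $\bar\mu_\fP$.
We call a point $\mathsf{x}\colon R\to\overline{\Q}_p$ \emph{classical} if $\delta_\fP/\mu_\fP$ specializes on units to $\prod_\sigma\sigma^{n_\sigma}$ for both $\fP$.
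Here $\sigma$ runs through the embeddings of $L_\fP$ and the $n_\sigma$ are positive multiples of $p^d-1$.

The following statement is of a well-known kind; the argument goes back to B\"ockle \cite{Bo1}.
\begin{Pro}\label{dense}
Every classical point $\mathsf{x}$ comes from a cuspidal automorphic representation $\pi_{\mathsf{x}}$ of $\GL_2(\A_L)$ of weight $(2n_\sigma+1)_\sigma$.
An element of $R$ that vanishes at all classical points is zero.
\end{Pro}
\begin{proof}
As $p$ is unramified in $H$, we have $H\cap L(\zeta_p)=L$.
Since $\chi(c_\infty)=-1$, the image of $\bar\rho$ on $G_{L(\zeta_p)}$ is absolutely irreducible of order prime to $p$, and hence adequate.
The weight one theta series of $\psi$ is congruent to a nearly ordinary form of regular weight.
Under these conditions every totally odd ordinary lift of regular weight is automorphic, and the ordinary deformation ring of a fixed regular weight and determinant is finite over $\cO$.
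These are Theorems 9.1 and 10.2 of \cite{Th}, combined with solvable base change (cf.~\cite{BLGGT}, Lemma 1.2.3 and Section 2.4).
This proves the first claim.
It also shows that $R$ is finite over $\mathbb{I}=\cO[[1+p(\cO_L\otimes\Z_p)]]$, a power series ring in $2d$ variables that acts through the characters $\delta_\fP/\mu_\fP$.

The ring $R$ has a presentation over $\cO$ with at least $2d$ more variables than relations (see \cite{Bo2}).
Indeed, in the Euler characteristic formula each $\fP$ contributes $2d$, each of the $2d$ real places contributes $-1$, and all other terms vanish.
Therefore the relations, a uniformizer of $\cO$ and the variables of $\mathbb{I}$ form a regular sequence, and $R$ is free over $\mathbb{I}$.

A tangent vector at $\mathsf{x}$ to the fibre over $\mathbb{I}$ is an ordinary extension of de Rham representations, so it is de Rham.
It gives a class in the adjoint Selmer group $\HH^1_g$, which vanishes by \cite{Al}, Theorem B.
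So the fibres of $R[1/p]$ over classical weights are reduced.
An element that vanishes at all classical points thus has coordinates in $\mathbb{I}$ that vanish on a Zariski dense set.
\end{proof}

\subsection{Kirillov functions}\label{Kirillov}
By the Kirillov function of a vector we mean $|\nu|^{-1/2}$ times the value of its Whittaker function at $\diag(\nu,1)$.
With this normalization a vector $\otimes W_\lambda$ in the finite part of $\pi_{\mathsf{x}}$ gives the Hilbert modular form
\begin{equation}\label{expansion}
\sum_{\nu\gg0}\Big(\prod_\sigma\sigma(\nu)^{n_\sigma}\prod_\lambda W_\lambda(\nu)\Big)\bq^\nu.
\end{equation}
We give the maximal compact subgroup of $T_\lambda$ volume one.
For a Schwartz function $f$ on $E_\lambda$ put
\begin{equation}\label{theta}
W_f(\nu)=\int_{T_\lambda}f(ge)\psi_\lambda(ge)\,dg\quad\mbox{if }\nu=a_\lambda\Nm e,
\end{equation}
and $W_f(\nu)=0$ if $\nu/a_\lambda$ is not a norm.
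Then $f\mapsto W_f$ is an $\SL_2(L_\lambda)$-equivariant map from the Weil representation of $(E_\lambda,a_\lambda\Nm)$ to the Kirillov model of the representation $\pi_\lambda$ attached to $\rho$ (see \cite{JL}, Sections 1, 3 and 4).

\begin{Lem}\label{family}
Let $\lambda\in S$.
To each $W$ in the Kirillov model of $\pi_\lambda$ one can attach, linearly in $W$, a function $W^R\colon L_\lambda^\times\to R[1/p]$ that specializes to $W$ at $\rho$ and has the following properties.
\begin{enumerate}[(i)]
\item Its values are polynomials in traces of elements of the Weil group of $L_\lambda$. These polynomials have bounded denominators and are independent of $\Sigma$ and of the $\mu_\fP$.
\item Specialization at a classical point $\mathsf{x}$ gives a $\GL_2(\cO_{L_\lambda})$-equivariant map to the Kirillov model of $\pi_{\mathsf{x},\lambda}$.
\item Suppose that $\lambda$ is non-split, $\psi_\lambda=\mu\circ\Nm$ and $\nu/a_\lambda$ is not a norm.
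The derivative of $W_f^R(\nu)$ along $\mu(1+\eps\delta')\oplus\mu\eta(1-\eps\delta')$, with $\delta'$ unramified and $\eps^2=0$, is
$2\delta'(\varpi_\lambda)\,\mu(\nu/a_\lambda)\,\mathrm{mult}(f,\nu)$, where $\varpi_\lambda$ is a uniformizer of $L_\lambda$.
\end{enumerate}
\end{Lem}
\begin{proof}
Only finitely many inertial types occur among the lifts of $\bar\rho$ at $\lambda$.
Let $\mathfrak{X}$ be the variety of semisimple representations of the Weil group with one of these types and determinant $\det\rho$.
Its coordinate ring is generated by finitely many traces.
We construct $W^R(\nu)$ as a function on $\mathfrak{X}$ that vanishes off the connected component $\mathfrak{X}_0$ of $\rho$.
If $\rho$ is irreducible at $\lambda$, then $\mathfrak{X}_0$ is a point and we take $W$.

Otherwise $\rho$ restricts to $\mu'\oplus\mu$, and $Y\mapsto\mu'Y^{-\ord}\oplus\mu Y^{\ord}$ is a cover $\mathbb{G}_m\to\mathfrak{X}_0$ of degree one or two.
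Write $W(\nu)=\mu(\nu)\int\mathsf{s}\big(\begin{smallmatrix}0&1\\-1&-r\end{smallmatrix}\big)\mathbf{e}(-\nu r)\,dr$ with $\mathsf{s}$ in the principal series.
Extend $\mathsf{s}$ to the section whose restriction to $\GL_2(\cO_{L_\lambda})$ is independent of $Y$.
This multiplies the integrand by $Y^{2\min(0,\ord r)}$ and gives Laurent polynomials $W_Y(\nu)$.
Let $W^R(\nu)$ be the trace to $\mathfrak{X}_0$ of $\vartheta(Y)W_Y(\nu)$, where $\vartheta$ is a Laurent polynomial that vanishes wherever the principal series is reducible.
If the cover is unramified at $Y=1$, we ask that $\vartheta-1$ have a double zero at $1$ and that $\vartheta$ have a double zero at any other point of the fibre.
If it is ramified, which forces $\lambda$ to be split, we ask that $\vartheta(1)=1/2$.

Claim (ii) now follows from local-global compatibility.
Uniformly in $Y$, the functions $W_Y$ are invariant under an open group of units, vanish for $\ord\nu\ll0$, and satisfy for $\ord\nu\gg0$ the recursion given by the characteristic polynomial of a Frobenius element.
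This bounds the denominators.
In the situation of (iii) we have $W_f(\nu)=\mu(\nu/a_\lambda)\bar f(\nu)$.
Fourier inversion gives
$$W_{f,Y}(\nu)=\mu(\nu/a_\lambda)\,Y^{\ord\nu}\sum_{i\geq0}Y^{-2i}\big(\av_i(\nu)-\av_{i-1}(\nu)\big),\qquad\av_{-1}=0.$$
We put $Y=1+\eps\delta'(\varpi_\lambda)$ and sum by parts.
\end{proof}

We write $\Phi_S$ as a sum of pure tensors and apply \eqref{theta} and the lemma to obtain a function $W_S^R$.
At $\fq\in\Sigma$ the eigenvalues of $\bar\rho(\mathrm{Frob}_\fq)$ have ratio $-1$.
So the universal deformation $\rho^R$ is a sum of two characters $\Psi_1\oplus\Psi_2$ at $\fq$, as in \cite{TW}.
For $\fP\mid p$ put $\alpha_\fP=\mu_\fP(a_\fP/b_\fP)$.
For integral $\nu$ we define
\begin{align*}
W^R_\fP(\nu)&=\alpha_\fP^{-1}\delta_\fP(\nu/b_\fP)&&\mbox{for }\fP\mid p,\\
W^R_\fq(\nu)&=\tfrac12\big(\Psi_1(\nu/a_\fq)+\Psi_2(\nu/a_\fq)\big)&&\mbox{for }\fq\in\Sigma,\\
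W^R_\lambda(\nu)&=\operatorname{tr}\operatorname{Sym}^{\ord\nu}\rho^R(\mathrm{Frob}_\lambda)&&\mbox{for all other }\lambda\notin S,
\end{align*}
and we extend these functions by zero.
At $\rho$ the last two specialize to $W_{\Phi_\lambda}$, and the first to $\mu_\fP(\nu/a_\fP)$.
The mean of the latter over the two choices of $\mu_\fP$ is $W_{\Phi_\fP}$.
A direct computation shows that Lemma \ref{family} (iii) also holds at inert places $\lambda\nmid p$ outside $S$.
For totally positive $\nu\in L$ let $\mathsf{a}_\nu$ be the product of all these functions at $\nu$.
There is an integer $C$, independent of $\Sigma$, with $p^C\mathsf{a}_\nu\in R$.

\begin{Lem}\label{derivation}
Let $\partial\colon R\to\cO/p^k$ be a continuous $\cO$-linear derivation at $\rho$.
Then $\mathsf{f}_\partial=\sum_\nu\partial(p^C\mathsf{a}_\nu)\bq^{\Tr_{L/F}\nu}$ lies in $\cV_k$, is fixed by $K^\Sigma$ and is killed by $\fw^2$.
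The form $h\mathsf{f}_\partial$ is obtained by replacing $W_S^R$ by
\begin{equation}\label{hecke2}
1_{\cO_\fl}(\Tr\nu)\psi(\varpi)^{-1}W_S^R(\varpi^2\nu)+\big(\ell\cdot1_{\varpi\cO_\fl}(\Tr\nu)-1\big)W_S^R(\nu)+\ell^2\psi(\varpi)W_S^R(\varpi^{-2}\nu).
\end{equation}
\end{Lem}
\begin{proof}
At a classical point, $\delta_\fP$ is the product of $\prod\sigma^{n_\sigma}$ and one of the two inducing characters of $\pi_{\mathsf{x},\fP}$, a twist of an unramified principal series.
The restriction of this character to the integers is the Kirillov function of a vector fixed by $\Gamma_0(\fP)\subseteq\SL_2(L_\fP)$.
So $\sum\mathsf{a}_\nu(\mathsf{x})\bq^\nu$ has the shape \eqref{expansion}.
The Weil representation of $\SL_2(L_S)$ restricts to that of $\SL_2(F_S)$ on $V_S$.
By Lemma \ref{family} (ii) the diagonal restriction of this form is therefore fixed by $K^\Sigma\times\Gamma_0(p)$.
The operator $h$ acts on it by \eqref{hecke2}, because the central character is $\psi\eta$ and $\eta$ is trivial on $F_\fl^\times$, as $V_\fl$ is split.

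By Proposition \ref{dense} and compactness, $\partial$ factors through the image of $R$ under finitely many classical points.
This image is a free $\cO$-module, so $\partial$ lifts to a functional $R\to\cO$ that is a linear combination of classical points.
Hence $\mathsf{f}_\partial$ is the reduction of a sum of classical forms with integral expansion, and (V1) applies.
An element $z\in\cO_{F_p}^\times$ acts by multiplying the coefficients $\mathsf{a}_\nu$ by $\mathrm{N}_{L/\Q}(z)\prod_\fP(\delta_\fP/\mu_\fP)^2(z)\in R$.
At $\rho$ this element equals $\mathrm{N}_{F/\Q}(z)^2$.
Since $\partial$ kills the square of the ideal of $\rho$, the form is killed by $\fw^2$.
\end{proof}

\subsection{First order deformations}\label{First}
Let $c\colon C_H\to\Z_p$ be a continuous homomorphism with local components $c_\iota$.
It is unramified outside $p$.
The matrix $\mathsf{n}=\rho(z_0)^{-1}\diag(1,0)$ is fixed by $G_H$.
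Let $B\in\HH^1(L,\ad^0\rho)$ be the corestriction of $c\cdot\mathsf{n}$.
It takes values in antidiagonal matrices and is unramified outside $S$ and $p$.
If $\kappa$ is an additive character of $C_E$, or of $E_\lambda^\times$, with $\kappa(\bar e)=-\kappa(e)$, we write $B_\kappa$ for the class of the deformation $\Ind(\psi(1+\eps\kappa))$.

\begin{Lem}\label{local}
Let $\lambda$ be non-split with $\psi_\lambda=\mu\circ\Nm$.
Put $\alpha=\mu(a_\lambda/b_\lambda)$ and, for $e\in E_\lambda^\times$,
$$u_\lambda(e)=\sum_{\iota\mid\lambda}\psi(\bar y_\iota)c_\iota(e),\qquad\kappa(e)=\frac{u_\lambda(\bar e)-u_\lambda(e)}{2\alpha}.$$
The local deformation with class $B+B_\kappa$ has the quotient character $\mu(1+\eps\delta')$, where
$\delta'(\Nm e)=\kappa(e)+u_\lambda(e)/\alpha$.
Moreover, $\alpha^2=\psi(a)\psi(y_\iota\bar y_\iota)$ for all $\iota\mid\lambda$.
\end{Lem}
\begin{proof}
We restrict along one of the maps $\theta_\iota$, say $\theta$, and write $j=\theta(j_\lambda)$.
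The others are $\theta_\iota=e_\iota^{-1}\theta e_\iota$ with $e_\iota\in C_E$.
By \eqref{yiota} we have $je_\iota z_0^{-1}e_\iota^{-1}=\bar y_\iota$, and thus
$$\rho(e_\iota)\,\mathsf{n}\,\rho(e_\iota)^{-1}=\psi(\bar y_\iota)\,\rho(j)^{-1}\diag(1,0).$$
The group $G_{E_\lambda}$ acts trivially on $\ad^0\rho$.
By Mackey's formula the corestriction of $c\cdot\mathsf{n}$ to $E$ restricts to the homomorphism $e\mapsto u_\lambda(e)\rho(j)^{-1}\diag(1,0)$.
The restriction of $B$ is the sum of this homomorphism and its conjugate under $j$.
We rescale the basis so that $\rho(j)=\big(\begin{smallmatrix}0&\alpha\\\alpha&0\end{smallmatrix}\big)$.
Then
$$(B+B_\kappa)(e)=\begin{pmatrix}\kappa(e)&u_\lambda(\bar e)/\alpha\\u_\lambda(e)/\alpha&-\kappa(e)\end{pmatrix}.$$
The row vector $(1,1)$ defines the quotient $\mu$ of $\rho$, and it is an eigenvector of this matrix with eigenvalue $\kappa(e)+u_\lambda(e)/\alpha$.
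As $p$ is odd, restriction to $G_{E_\lambda}$ is injective on cohomology, and the first claim follows.
The second follows from $\alpha^2=\psi(j^2)$.
\end{proof}

For $\lambda\nmid p$ we have $\kappa=0$ in this lemma, and $\delta'$ is unramified with $2\delta'(\varpi_\lambda)=u_\lambda(\varpi_\lambda)/\alpha$.
At all other places $\lambda\nmid p$ the class $B$ does not change the local traces.
For split $\lambda$ this is because $B$ is antidiagonal.
If $\lambda$ is non-split and $\chi$ is non-trivial on $T_\lambda$, the antidiagonal matrices have finite local cohomology.
For $\lambda\mid p$ the character $\kappa$ is in general non-trivial on $\Gamma_x$, so it does not extend to a global character unramified outside $p$.
This is the reason for the auxiliary primes.

\begin{Lem}\label{auxiliary}
For every $k\geq1$ there is a set $\Sigma$ of auxiliary primes, avoiding any given finite set, with the following property:
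every continuous homomorphism $T(F_p)\to\cO/p^k$ extends to $T(\A)/T(F)$, trivially at $S$ and $\infty$ and unramified outside $\Sigma$ and $p$.
\end{Lem}
\begin{proof}
Let $\mathcal{U}\subseteq T(F)$ be the finitely generated group of $S$-units.
The group $T(F_S)$ surjects onto $\cC$, and $\cO/p^k$ is an injective $\Z/p^k$-module.
So it is enough to find $\Sigma$ such that $\mathcal{U}/p^k$ injects into $\prod_{\fq\in\Sigma}(\cO_L/\fq)^\times/p^k$.
Let $\gamma$ be non-trivial in $\mathcal{U}/p^k$.
It is not a $p^k$-th power in $E$, since $\gamma=e^{p^k}$ gives $\gamma^2=(e/\bar e)^{p^k}$.
The group $\Gal(H(\zeta_{p^k})/E)=\cC\times(\Z/p^k)^\times$ is abelian and contains an element that inverts $\zeta_{p^k}$.
So its cohomology with values in the $p^k$-th roots of unity vanishes, and $\gamma$ is not a $p^k$-th power in $H(\zeta_{p^k})$.
The Kummer character of $\gamma$ is therefore non-zero on some element of $G_{E(\zeta_{p^k})}$ that restricts to $c_\infty$ on $H$.
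By Chebotarev's theorem infinitely many primes of degree one have this Frobenius element.
They are auxiliary and detect $\gamma$.
\end{proof}

We now consider the series
$$\cG_n=\sum_{m\gg0}\Big(\sum_{\iota\mid p}c_\iota\big(\Pi_n(y_\iota,m)\big)+\sum_{\iota\nmid p}d_n(y_\iota,m)\,c_\iota(\varpi_\lambda)\Big)\bq^m,$$
where $\iota$ runs through the places of $H$ above the finite non-split places $\lambda$ of $L$.

\begin{Pro}\label{modular}
Assume that \eqref{star} holds, or that $c_\iota(\bar e)=c_\iota(e)$ for all $\iota\mid p$.
There is an absolute constant $n_0$ such that $\cG_{n_0}$ lies in $\cV(K)[1/p]$ and is killed by $\fw^2$, and $\cG_n=t^{n-n_0}\cG_{n_0}$ for $n\geq n_0$.
\end{Pro}
\begin{proof}
We fix $k$.
Identities in $\cO/p^k$ are understood after multiplication by a power of $p$ that is independent of $k$ and $\Sigma$.
If \eqref{star} holds, we take $\Sigma$ as in Lemma \ref{auxiliary}.
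Otherwise we take $\Sigma=\emptyset$.
Let $\chi$ be odd and choose $\mu_{\fP_1},\mu_{\fP_2}$.
For $i=1,2$ there is a character $\kappa_i\colon C_E\to\cO/p^k$, factoring through $e\mapsto e/\bar e$, that agrees at $\fP_i$ with the character of Lemma \ref{local}, is trivial at $S$ and at the other prime above $p$, and is unramified at all remaining places outside $\Sigma$.
Without \eqref{star} we take $\kappa_i=0$.
We may assume that $\alpha_{\fP_i}\kappa_i$ is independent of the choice of the $\mu_\fP$.
By Lemma \ref{local} the class $B+B_{\kappa_1}+B_{\kappa_2}$ defines a derivation $\partial\colon R\to\cO/p^k$.
Let $\mathsf{f}_\chi$ be the mean of $\mathsf{f}_\partial$ over the four choices of the $\mu_\fP$.
We compute its expansion.

\emph{Step 1: the terms that survive.}
The Leibniz rule gives $\partial\mathsf{a}_\nu=\partial_0\mathsf{a}_\nu+\partial_1\mathsf{a}_\nu+\partial_2\mathsf{a}_\nu$.
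Here $\partial_0$ is the contribution of $B$ at the places not dividing $p$.
For $i=1,2$ the term $\partial_i$ is the contribution of $\kappa_i$ at these places together with the derivative of $W^R_{\fP_i}$.
Changing $\mu_{\fP_i}$ multiplies all three terms by $\eta_{\fP_i}(\nu/a)$.
It also changes the sign of $\alpha_{\fP_i}$, which multiplies $\partial_i\mathsf{a}_\nu$ by a further $-1$.

The set of places at which $\nu/a$ is not a norm consists of an odd number of finite places.
In the mean, $\partial_0$ survives only if this set contains no prime above $p$, and $\partial_i$ survives only if $\fP_i$ is its only prime above $p$.
At its places $\lambda\nmid p$ the local factor vanishes at $\rho$ and is not affected by $\kappa_1$ and $\kappa_2$.
So the coefficient vanishes unless the set consists of a single place $\lambda$, that is, unless $\nu=b_\lambda\Nm v$ with $v\in V^\lambda$.

We choose representatives of $\cC$ in $T(F_S)$.
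There is a constant $C_0\in\Q^\times$ such that
\begin{equation}\label{volume}
\int_{T(\A^\infty)}f(g)\,dg=C_0\sum_{g\in\cC}\ \sum_{\gamma\in\Gamma_x\backslash T(F)}f(g\gamma)
\end{equation}
for all finitely supported functions $f$ on $T(\A)/T(F_\infty)U$.

\emph{Step 2: the places $\lambda\nmid p$.}
Suppose first that $\chi$ is trivial on $T_\lambda$, and let $y$ be adapted to $\lambda$.
We have $\mu(\nu/a_\lambda)=\psi_\lambda(v)/\alpha$, and $\psi$ is trivial on $E^\times$.
By \eqref{theta} and Lemmas \ref{family} and \ref{local} the coefficient at $\nu$ is
$$\frac{u_\lambda(\varpi_\lambda)}{\alpha^2}\int_{T(\A^\infty)}\Phi_{gy}(v)\psi(gy)\,dg=\psi(a)^{-1}\sum_{\iota\mid\lambda}c_\iota(\varpi_\lambda)\int_{T(\A^\infty)}\Phi_{gy_\iota}(v)\chi(g)\,dg.$$
For the equality, note that the first integral is independent of $y$, and take $y=y_\iota$ in the term of $u_\lambda$ indexed by $\iota$.
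If $\chi$ is non-trivial on $T_\lambda$, both the coefficient and the right hand side vanish.
Comparing \eqref{hecke2} with \eqref{hecke} we see that applying $t^n$ replaces $\Phi_{gy_\iota}$ by $t^n\Phi_{gy_\iota}$.
By \eqref{volume}, the sum of the resulting terms over all $\nu$ of trace $m$ is
\begin{equation}\label{away}
C_0\,\psi(a)^{-1}\sum_{g\in\cC}\chi(g)\sum_{\iota\mid\lambda}d_n(gy_\iota,m)\,c_\iota(\varpi_\lambda).
\end{equation}

\emph{Step 3: the places $\fP=\fP_i$.}
Put $\psi_\eps=\psi(1+\eps\kappa_i)$, $u=u_\fP$ and $\alpha=\alpha_\fP$.
At $\fq\in\Sigma$ the characters $\Psi_1,\Psi_2$ specialize to the two components of $\psi_\eps$ on $E_\fq=L_\fq\times L_\fq$.
So $W^R_\fq$ specializes to the integral \eqref{theta} for $\psi_\eps$ and the Schwartz function
$$\Phi_{\eps,\fq}(e_1,e_2)=\tfrac12\Big(\tfrac{\Psi_2}{\Psi_1}(e_1)\,1_{\cO_\fq^\times\times\cO_\fq}+\tfrac{\Psi_1}{\Psi_2}(e_2)\,1_{\varpi_\fq\cO_\fq\times\varpi_\fq^{-1}\cO_\fq^\times}\Big).$$
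Modulo $\eps$ this function is $\frac12(1-g_\fq)\Phi_\fq$, where $g_\fq=(\varpi_\fq,\varpi_\fq^{-1})\in T_\fq$ has class $c_\infty$.
The product $\Phi_{\eps,\fq}\psi_{\eps,\fq}$ is invariant under the maximal compact subgroup of $T_\fq$.
At every other place different from $\fP$ the local factor is the integral \eqref{theta} for $\psi_\eps$ and $\Phi$ itself, after taking the mean at the second prime above $p$.
At $\fP$, Lemma \ref{local} gives the factor
$$\alpha^{-1}\,\psi_{\eps,\fP}(v)\,\big(1+\eps u(v)/\alpha\big)$$
for integral $\nu$.

Let $\Phi_\eps$ be the prime-to-$p$ part of $\Phi$, modified at $\Sigma$ as above, and let $y$ be one of the $y_\iota$ with $\iota\mid\fP$.
We multiply the local factors, use that $\psi_\eps$ is trivial on $E^\times$, and apply \eqref{volume}.
The contribution of $\fP$ is the coefficient of $\eps$ in
$$\frac{C_0}{\alpha}\sum_{g\in\cC}\psi_\eps^\fP(gy)\sum_{v\in\Gamma_x\backslash V^\fP_+}\Phi_\eps(gyv)\,1_\Lambda(v)\,\big(1+\eps u(v)/\alpha\big)\,\bq^{q(v)},$$
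where $\psi_\eps^\fP$ is the part of $\psi_\eps$ away from $\fP$.
For $\gamma\in\Gamma_x$ the components of $\kappa_i$ at $\Sigma$ add up to $-\kappa_{i,\fP}(\gamma)=u(\gamma)/\alpha$.
Hence $\Phi_{\eps,\Sigma}(yv)(1+\eps u(v)/\alpha)$ is $\Gamma_x$-invariant.
After applying $t^n$, the term of index $g$ is therefore $C_0\alpha^{-2}\psi(gy)$ times a series as in Lemma \ref{error}, with $\varphi^\flat=\prod_\fq\frac12(1-g_\fq)\Phi_\Sigma$.
Each $g_\fq$ inverts $\Pi_n$, so each factor $\frac12(1-g_\fq)$ acts trivially on $u(\Pi_n)$.
By that lemma the coefficient of $\bq^m$ is
\begin{equation}\label{atp}
\frac{C_0}{\alpha^2}\sum_{g\in\cC}\psi(gy)\,u\big(\Pi_n(gy,m)\big)=C_0\,\psi(a)^{-1}\sum_{g\in\cC}\chi(g)\sum_{\iota\mid\fP}c_\iota\big(\Pi_n(gy_\iota,m)\big),
\end{equation}
up to the coefficient of a form $t^{n-n_0}\mathsf{f}$ with $\mathsf{f}$ fixed by $K^\Sigma$ and killed by $\fw$.
The equality in \eqref{atp} is obtained as in Step 2.
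Without \eqref{star} we have $\kappa_i=0$ and $u$ is trivial on $\Gamma_x$.
Then \eqref{atp} follows directly from \eqref{unfold}, with $\mathsf{f}=0$.

\emph{Step 4: removing the auxiliary primes.}
We multiply \eqref{away} and \eqref{atp} by $\psi(a)/C_0$ and sum over all places and all odd $\chi$.
The inner sums are odd functions of $g$, so the result is $|\cC|$ times the coefficient of $\cG_n$.
Together with Lemma \ref{derivation} this gives an integer $C'$, independent of $k$ and $\Sigma$, such that
$$p^{C'}\cG_n\equiv t^{n-n_0}\mathsf{g}_k\bmod p^k\qquad\mbox{for all }n\geq n_0,$$
where $\mathsf{g}_k\in\cV_k$ is fixed by $K^\Sigma$ and killed by $\fw^2$.
By (V1) the form $\mathsf{g}_k$ is independent of $\Sigma$.
We repeat the argument with a set $\Sigma'$ that lies above different rational primes.
The groups $K^\Sigma$ and $K^{\Sigma'}$ generate $K$, so $\mathsf{g}_k\in\cV(K)/p^k$ by (V2).
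The claim follows by letting $k$ tend to infinity.
\end{proof}

\section{The reciprocity law}

\subsection{The main theorem}\label{Main}
Let $m\in F$ be totally positive and $p$-integral.
The second condition is harmless, as $D(\varphi,m)=D(\varphi,p^{2j}m)$ for sufficiently divisible $j$.
The completion of $H$ at a place $\iota\mid\fP$ is $E_\fP$.
So the special values define an element
$$\bJ=\big(J_n(y_\iota,m)\big)_{\iota\mid p}\in(H\otimes\Q_p)^\times.$$
By \eqref{shimura} its component at $\iota_0$ is $J_n(\varphi,m)[x]$, and its component at $\iota_0\circ\sigma_e$ is the value obtained by translating $\varphi$ and the sign function by $e/\bar e$.
Algebraicity together with Shimura reciprocity is thus the assertion that a power of $\bJ$ lies in $H^\times$.
We write $\Nm$ also for the componentwise norm $\prod_\iota E_\fP^\times\to\prod_\iota F_p^\times$.
For a place $\iota$ of $H$ above $\lambda$ we normalize $\ord_\iota$ by $\ord_\iota(\varpi_\lambda)=1$.

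\begin{Thm}\label{main}
Let $n$ be large.
For every special point $x$ and every $m$ there are an integer $N\geq1$ and an element $\beta\in H^\times$ with the following properties.
\begin{enumerate}[(i)]
\item Let $\iota$ lie above a prime $\lambda\nmid p$ of $L$. Then $\ord_\iota(\beta)=0$ if $\lambda$ splits in $E$, and otherwise $\ord_\iota(\beta)=N\cdot d_n(y_\iota,m)$ with $d_n$ as in \eqref{mult}.
\item If \eqref{star} holds, then $\bJ^N/\beta$ lies in the closure of $\cO_H^\times$.
\item In all signatures $\Nm(\bJ^N/\beta)$ lies in the closure of $\Nm(\cO_H^\times)$.
\end{enumerate}
\end{Thm}
\begin{proof}
Let $c$ be as in Proposition \ref{modular} and put $\mathsf{g}=e_{\mathrm{ord}}\cG_{n_0}$.
The elements of $\fw\mathsf{g}$ are ordinary of weight two, so $t$ kills them by (V3) and the choice of $P$.
Then $t\mathsf{g}$ is ordinary of weight two, and $t^2\mathsf{g}=0$.
Hence $e_{\mathrm{ord}}\cG_n=0$ for $n\geq n_0+2$.
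By Proposition \ref{limit} and \eqref{stable} the vanishing of the $m$-th coefficient reads
\begin{equation}\label{artin}
\sum_{\iota\mid p}c_\iota(\bJ_\iota)+\sum_{\iota\nmid p}d_n(y_\iota,m)\,c_\iota(\varpi_\lambda)=0.
\end{equation}
Since the class group of $H$ is finite, there are $N$ and $\beta$ such that (i) holds and $\mathbf{u}=\bJ^N/\beta$ lies in $(\cO_H\otimes\Z_p)^\times$.
As $c$ vanishes on the principal idele $\beta$, equation \eqref{artin} gives $c(\mathbf{u})=0$.

By class field theory, every continuous homomorphism $(\cO_H\otimes\Z_p)^\times\to\Z_p$ that kills $\cO_H^\times$ has a non-zero multiple that extends to $C_H$.
If \eqref{star} holds, all these homomorphisms kill $\mathbf{u}$.
So $\mathbf{u}$ has finite order modulo the closure of $\cO_H^\times$.
In general the same argument applies to the homomorphisms that factor through $\Nm$, and $\Nm\mathbf{u}$ has finite order modulo the closure of $\Nm(\cO_H^\times)$.
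It remains to replace $\bJ^N$ and $\beta$ by a common power.
\end{proof}

\begin{Rem}
Only odd characters of $\cC$ occur in $\bJ$.
Such a character has multiplicity $4d$ in $(\cO_H\otimes\Z_p)^\times$.
Its multiplicity in $\cO_H^\times$ is $2d-s$, the number of complex places of $E$.
So under \eqref{star} the theorem gives at least $2d+s$ independent linear relations among the $4d$ logarithms belonging to each odd character.
The Hecke operator $t^n$ depends only on $(V,\varphi)$.
No condition is imposed on the discriminant or the conductor of $x$ away from $p$.
\end{Rem}

\begin{Cor}\label{exact}
Let $n$ be large.
\begin{enumerate}[(i)]
\item Assume \eqref{star}. If $M\subseteq H$ is a CM field with complex conjugation $c_M$, then a power of $\mathrm{N}_{H/M}(\bJ)^{1-c_M}$ lies in $M^\times$.
\item Assume that $E$ is totally real. Then a power of $\Nm\bJ$ lies in $\Nm(H^\times)$. If \eqref{star} holds, a power of $\bJ$ lies in $H^\times$.
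\end{enumerate}
\end{Cor}
\begin{proof}
The image of $\cO_M^\times$ under $1-c_M$ is finite, which gives (i).
In (ii) we have $\bJ^2=\bJ^{1-c_\infty}$.
Either $c_\infty=1$, or $H$ is a CM field with complex conjugation $c_\infty$ and the same argument applies.
\end{proof}

\subsection{Quaternionic and Bianchi singular moduli}\label{Moduli}
We first translate the theorem to the setting of \cite{Ge}, Section 2.3.
Let $\mathsf{B}$ be a quaternion algebra over $F$ that is split at $p$ and at exactly $r\geq1$ real places.
Let $\Gamma^p$ be a $p$-arithmetic congruence subgroup of its norm one group, with closure $U_{\mathsf{B}}$ in $\mathsf{B}(\A^{p\infty})$.
We take $V=\mathsf{B}$, so that $s=2r$.
Let $\varphi$ be the characteristic function of $U_{\mathsf{B}}+\mathfrak{n}\mathcal{R}$, where $\mathcal{R}\supseteq U_{\mathsf{B}}$ is a compact open subring and the ideal $\mathfrak{n}$ is small.
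Then $\varphi$ is fixed by $\Gamma^p\times\Gamma^p$, and the vectors of norm one in its support are the elements of $\Gamma^p$.
Replacing $P$ by a multiple, we may assume that $P(h_2)$ kills the cohomology of $\Gamma^p$ in degree $r$ with values in invertible analytic functions on $\mathcal{H}_p$.

By \cite{Ge}, Section 2.2, the divisor of a cocycle of degree $r$ for $\Gamma^p$ is supported on finitely many orbits of points $\tau\in\mathcal{H}_p$ such that $F(\tau)/F$ is quadratic and split at exactly the $r$ real places that split $\mathsf{B}$.
Let $\tau_1,\tau_2$ be two such points.
Assume that $F(\tau_1)\not\cong F(\tau_2)$ and that $p$ is unramified in both fields.
Left and right multiplication make $\mathsf{B}$ a hermitian line over $E=F(\tau_1)\otimes_FF(\tau_2)$, and $L$ is the third quadratic subfield.
So $x=(\tau_1,\tau_2)$ is a special point.

We pass from two variables to one (compare \cite{Sp} for $F=\Q$).
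Restrict $J_n(\varphi,1)$ to $\Gamma^p_{\tau_1}\times\Gamma^p$, set $z_1=\tau_1$, and take the slant product with the fundamental class of a torsion-free subgroup of finite index in $\Gamma^p_{\tau_1}$.
The result is a cocycle $J_{\tau_1}$ of degree $r$ on $\mathcal{H}_p$.
The slant product of $D(\varphi,1)$ records intersection numbers with the flats attached to the points of $\Gamma^p\tau_1$.
Up to a multiple this is the class $D_{\tau_1}$ attached to that orbit in \cite{Ge}.
Since $h_1\varphi=h_2\varphi$, the divisor of $J_{\tau_1}$ is a non-zero multiple of $P(h_2)^{2n}D_{\tau_1}$.
It is non-trivial, because divisor classes of infinite order are not Hecke torsion (\cite{Ge}, Section 2.2).
By construction $J_{\tau_1}(\tau_2)$ and $J_n(\varphi,1)[x]$ agree up to non-zero powers.

\begin{Cor}
There is a non-zero Hecke operator $t'$, depending only on $\Gamma^p$, with the following property.
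Let $J$ be a rigid meromorphic cocycle of degree $r$ for $\Gamma^p$.
Let $\tau_2$ be such that $(\tau_1,\tau_2)$ is as above for every $\tau_1$ in the support of the divisor of $J$.
Then a power of $(t'J)(\tau_2)$ is a product of powers of the values $J_n(\varphi,1)[(\tau_1,\tau_2)]$.
Theorem \ref{main} (iii) applies to these values, and so does Theorem \ref{main} (ii) if $r=1$.
\end{Cor}
\begin{proof}
A power of $P(h_2)^{2n-2}J$ has the same divisor as a product of powers of the cocycles $J_{\tau_1}$ formed with $n-1$.
The quotient is analytic, so it is killed by $P(h_2)^2$.
This operator turns $J_{n-1}(\varphi,1)$ into $J_n(\varphi,1)$, because $h_1-h_2$ kills $D(\varphi,1)$ and hence $J_{n-1}(\varphi,1)$.
We may take $t'=P(h_2)^{2n}$.
\end{proof}

The case $r=1$ is that of the almost totally complex extensions considered in \cite{GMX}.
If moreover $F=\Q$, then $E$ is totally real and the values are algebraic by Corollary \ref{exact}.

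Finally, let $F=\Q$ and let $V$ have signature $(3,1)$.
Then \eqref{star} holds and $E$ is a quartic field with one complex place, so our special points are the big ATR points of \cite{DGL} and \cite{GGM}.
Let $J$ be a rigid meromorphic cocycle with divisor $\sum_ic_iD(\varphi_i,m_i)$.
We can choose one prime $\fl$ and one polynomial $P$ that work for all the $\varphi_i$ and for the level of $J$.
Then $t^nJ=\prod_iJ_n(\varphi_i,m_i)^{c_i}$, and Theorem \ref{main} (i) and (ii) apply to each factor at every big ATR point that is unramified at $p$.

\begin{Rem}
Since $\beta$ is determined up to a global unit, algebraicity and reciprocity for these values are now equivalent to the statement that a power of $\mathbf{u}\in\overline{\cO_H^\times}$ lies in $\cO_H^\times$.
Our method tests $\bJ$ against idele class characters with values in $\Z_p$, and these cannot distinguish the two groups.
\end{Rem}

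\begin{thebibliography}{99}

\bibitem{Al} P.~B. Allen. Deformations of polarized automorphic Galois representations and adjoint Selmer groups. \emph{Duke Math. J.} 165, 2016.

\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor. Potential automorphy and change of weight. \emph{Ann. of Math.} 179, 2014.

\bibitem{BDGR} L.~Beneish, H.~Darmon, L.~Gehrmann and M.~Roset. The Gross--Kohnen--Zagier theorem via $p$-adic uniformization. Preprint, 2024.

\bibitem{Bo1} G.~B\"ockle. On the density of modular points in universal deformation spaces. \emph{Amer. J. Math.} 123, 2001.

\bibitem{Bo2} G.~B\"ockle. Presentations of universal deformation rings. In \emph{$L$-functions and Galois representations}, LMS Lecture Note Ser. 320, 2007.

\bibitem{BKY} J.~H. Bruinier, S.~Kudla and T.~Yang. Special values of Green functions at big CM points. \emph{Int. Math. Res. Not.}, 2012.

\bibitem{Da} M.~A. Daas. CM-values of $p$-adic $\Theta$-functions. arXiv:2309.17251.

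\bibitem{DGL} H.~Darmon, L.~Gehrmann and M.~Lipnowski. Rigid meromorphic cocycles for orthogonal groups. arXiv:2308.14433.

\bibitem{DLR} H.~Darmon, A.~Lauder and V.~Rotger. Overconvergent generalised eigenforms of weight one and class fields of real quadratic fields. \emph{Adv. Math.} 283, 2015.

\bibitem{DPV} H.~Darmon, A.~Pozzi and J.~Vonk. The values of the Dedekind--Rademacher cocycle at real multiplication points. arXiv:2103.02490.

\bibitem{DV} H.~Darmon and J.~Vonk. Singular moduli for real quadratic fields: a rigid analytic approach. \emph{Duke Math. J.} 170, 2021.

\bibitem{Ge} L.~Gehrmann. On quaternionic rigid meromorphic cocycles. arXiv:2009.04957.

\bibitem{GGM} L.~Gehrmann, X.~Guitart and M.~Masdeu. Evaluation of Bianchi rigid meromorphic cocycles at big ATR points. arXiv:2511.21171.

\bibitem{GS} L.~Gehrmann and S.~Sprehe. On the abundance of rigid meromorphic cocycles for quadratic forms in four variables. arXiv:2609.24309.

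\bibitem{GZ} B.~Gross and D.~Zagier. On singular moduli. \emph{J. Reine Angew. Math.} 355, 1985.

\bibitem{GMX} X.~Guitart, M.~Masdeu and X.~Xarles. A quaternionic construction of $p$-adic singular moduli. arXiv:2010.06898.

\bibitem{Hi1} H.~Hida. On $p$-adic Hecke algebras for $\GL_2$ over totally real fields. \emph{Ann. of Math.} 128, 1988.

\bibitem{Hi2} H.~Hida. \emph{$p$-adic automorphic forms on Shimura varieties}. Springer, 2004.

\bibitem{JL} H.~Jacquet and R.~P. Langlands. \emph{Automorphic forms on $\GL(2)$}. Lecture Notes in Math. 114, 1970.

\bibitem{KM} S.~Kudla and J.~Millson. Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables. \emph{Publ. Math. IH\'ES} 71, 1990.

\bibitem{KRY} S.~Kudla, M.~Rapoport and T.~Yang. On the derivative of an Eisenstein series of weight one. \emph{Int. Math. Res. Not.}, 1999.

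\bibitem{Se} J.-P. Serre. Modular forms of weight one and Galois representations. In \emph{Algebraic number fields (Durham, 1975)}, Academic Press, 1977.

\bibitem{Sp} S.~Sprehe. Antisymmetry of real quadratic singular moduli. arXiv:2603.09764.

\bibitem{Ta} J.~Tate. Number theoretic background. In \emph{Automorphic forms, representations and $L$-functions}, Proc. Sympos. Pure Math. 33, Part 2, 1979.

\bibitem{TW} R.~Taylor and A.~Wiles. Ring-theoretic properties of certain Hecke algebras. \emph{Ann. of Math.} 141, 1995.

\bibitem{Th} J.~Thorne. On the automorphy of $l$-adic Galois representations with small residual image. \emph{J. Inst. Math. Jussieu} 11, 2012.

\end{thebibliography}

\end{document}
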